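# Rigid and simple normal surface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no normal complex surface singularity is rigid. Moreover, every non-rational one has a nontrivial one-parameter deformation with constant geometric genus. We then prove Stevens's conjecture in full: a normal surface singularity is simple if and only if it is taut and quasi-homogeneous. This holds exactly when its second plurigenus vanishes.

## 1. Introduction

A *singularity* is a non-smooth germ of a normal complex surface. It is *rigid* if all its deformations are trivial, that is, if $\tau=\dim T^1$ is zero. It is *simple* if only finitely many isomorphism classes of singularities occur in a small representative of its semi-universal deformation. It is *taut* if it is determined by its resolution graph.

### Previous results

It is an old conjecture that rigid normal surface singularities do not exist; see Greuel's survey [Gr]. Non-rigidity was known for smoothable singularities, among them the rational ones [Ar], and for quasi-homogeneous ones (see Wahl [W3]). In dimension at least three, isolated quotient singularities are rigid, by a theorem of Schlessinger.

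Stevens [St] conjectured that the simple singularities are exactly the rational singularities whose graph is obtained from that of a rational double or triple point by making any number of vertex weights more negative. We call these singularities *listed*. As he points out, the conjecture excludes rigid singularities, and also singularities whose infinitesimal deformations are all obstructed.

Stevens proved that a simple *rational* singularity is listed. He also proved that listed quadruple points and listed sandwiched singularities are simple. Quotient singularities [EV] and rational triple points [FN] were already known to be simple. Among non-rational singularities, simpleness had been excluded in special classes, such as complete intersections, singularities of codimension two [FN], and minimally elliptic singularities [Ka]. Both directions of the conjecture remained open.

### New results

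**Theorem A.** *No normal surface singularity is rigid. If $X$ has Cohen–Macaulay type $r$, then*
$$\tau(X)\ge 2(r-1).$$
*If $X$ is Gorenstein, then*
$$\tau(X)\ge 2\operatorname{mult}X-\operatorname{embdim}X\ge \operatorname{mult}X-1 .$$

The first bound is attained by the cones over rational normal curves of degree at least three, and the second by $A_1$.

**Theorem B.** *Every non-rational normal surface singularity $X$ has a nontrivial deformation over a disc which admits a simultaneous resolution and satisfies*
$$\sum_{x\in X_t}p_g(X_t,x)=p_g(X)\quad\text{for all }t.$$

Rational singularities are smoothable. So the semi-universal base of every normal surface singularity has positive dimension.

Let $(Y,E)\to X$ be a good resolution, with $E$ reduced. Watanabe's second plurigenus [Wt] is
$$\delta_2(X)=\dim H^0(Y\setminus E,\,2K)/H^0(Y,\,2K+E).$$
It does not depend on the good resolution.

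**Theorem C.** *For a normal surface singularity $X$ the following are equivalent.*

1. *$X$ is simple.*
2. *Only countably many isomorphism classes of singularities occur in a small representative of its semi-universal deformation.*
3. *$X$ is listed.*
4. *$X$ is taut and quasi-homogeneous.*
5. *$\delta_2(X)=0$.*

The equivalence of (3) and (4) is part of Laufer's classification [La], in the form recorded in [St, §2]. See [PS] for a recent proof of that classification.

Theorems A and B rest on one observation. Multiplication by a general function compares the cohomology of a bundle with that of a suitable twist. This turns Riemann–Roch into a lower bound for the number of deformations, without any vanishing theorem for that bundle. Theorem B implies that simple singularities are rational.

That listed singularities are simple follows once $\delta_2$ is recognised as the relevant invariant. Its relation to equisingular moduli is due to Wahl [W4, W5] (see also [BPSS]), and its semicontinuity to Ishii [Is]. We include short proofs of the cases we need.

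## 2. Conventions and standard facts

Let $(R,\mathfrak m)$ be the local ring of $X$. We use a small Stein representative and put $U=X\setminus\{0\}$. For a resolution $Y\to X$, let $E=\sum E_i$ be the reduced exceptional curve, $K$ the canonical class and $\Theta$ the tangent sheaf. A *cycle* is a divisor supported on $E$. Sections over $Y$ or $U$ are understood as germs along $E$.

Coherent sheaves on $Y$ have finite-dimensional $H^1$ and zero $H^2$. We have $H^1(Y,K)=0$ and $p_g=h^1(\mathcal O_Y)$.

**Riemann–Roch.** For an effective cycle $A$ we have $\chi(\mathcal O_A)=-\frac12A(A+K)$. For a bundle $\mathcal F$ of rank two,
$$\chi(\mathcal F|_A)=-A(A+K)+c_1(\mathcal F)\cdot A. \tag{2.1}$$

**Duality.** For a vector bundle $\mathcal F$, put $\mathcal F'=\mathcal F^\vee\otimes\mathcal O(K)$. Then $H^1(Y,\mathcal F)$ is dual to $H^1_E(\mathcal F')$. The maps $H^1_E\to H^1$ for $\mathcal F$ and $\mathcal F'$ are transposes up to sign. The local cohomology sequence therefore gives
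$$\dim\operatorname{im}\big(H^1(Y,\mathcal F)\to H^1(U,\mathcal F)\big)=\dim H^0(U,\mathcal F')/H^0(Y,\mathcal F'). \tag{2.2}$$

**Logarithmic vector fields.** Let $S=\ker(\Theta\to\mathcal O_E(E))$ be the sheaf of vector fields tangent to $E$. It is reflexive, hence locally free, even if $E$ does not have normal crossings. Its first Chern class is $-K-E$. On the minimal resolution,
$$H^1(Y,S)\to H^1(U,\Theta)\quad\text{is injective.} \tag{2.3}$$
To see this, let $\sigma:Y'\to Y$ be the minimal good resolution, with logarithmic tangent sheaf $S'$. Wahl's vanishing theorem [W1] states that $H^1_{E'}(S')=0$, so $H^1(Y',S')$ injects into $H^1(U,\Theta)$. The map $\sigma$ successively blows up singular points of the reduced exceptional curve, and logarithmic fields vanish at such points. Hence $\sigma_*S'=S$, and $H^1(Y,S)$ injects into $H^1(Y',S')$.

**Lifting cycles.** Let $\mathcal Y\to B$ be a deformation of $Y$ over a smooth germ. Let $A$ be an effective cycle with $H^0(\mathcal O_A(A))=0$. By the usual obstruction theory of the relative Hilbert or Douady space (cf. [Ko, I.2]),
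$$A\text{ lifts flatly over a closed subgerm of }B\text{ of codimension}\le h^1(\mathcal O_A(A)). \tag{2.4}$$

## 3. Proof of Theorem A

**Lemma 3.1.** *Let $0\neq f\in\mathfrak m$ have divisor $Z+H$ on $Y$, where $Z$ is a cycle and $H$ has no exceptional component. For every vector bundle $\mathcal F$,*
$$\dim \frac{H^0(\mathcal F)}{H^0(\mathcal F(-Z))}=\chi(\mathcal F|_Z)+\dim\ker\big(H^1(\mathcal F)\to H^1(\mathcal F(H))\big).$$

*Proof.* By the restriction sequence for $Z$, the left side equals
$$\chi(\mathcal F|_Z)+h^1(\mathcal F)-h^1(\mathcal F(-Z)).$$
Multiplication by $f$ identifies $\mathcal F(H)$ with $\mathcal F(-Z)$. Since $H$ is finite over $X$, coherent sheaves on $H$ have no $H^1$. Hence $H^1(\mathcal F)\to H^1(\mathcal F(H))$ is surjective. ∎

*Proof of Theorem A.* Let $\omega$ be the canonical module of $R$. We use the standard dual description of $T^1$ (cf. [BK]):
$$\tau=\dim\operatorname{coker}\big(\Omega^1_R\otimes\omega\to H^0(U,\Omega^1\otimes\mathcal O(K))\big). \tag{3.1}$$
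Indeed, $T^1=\operatorname{Ext}^1(\Omega^1_R,R)$ and $R=\mathbf R\!\operatorname{Hom}(\omega,\omega)$. The modules $\operatorname{Tor}_i(\Omega^1_R,\omega)$ have finite length for $i>0$, and $\omega$ has depth two. So $T^1=\operatorname{Ext}^1(\Omega^1_R\otimes\omega,\omega)$. By local duality this is dual to $H^1_{\mathfrak m}(\Omega^1_R\otimes\omega)$, which is the cokernel in (3.1).

Choose a good resolution on which $\mathfrak m\mathcal O_Y=\mathcal O(-Z)$ and on which the forms in $\omega$ generate an invertible sheaf $M$. Then $-Z$ is nef, $Z\ge E$, and $-Z^2=\operatorname{mult}X$. Put
$$\mathcal F=\Omega^1_Y(\log E)\otimes M .$$
For $g\in\mathfrak m$, the form $dg$ is a section of $\Omega^1(\log E)(-Z)$. Hence the image of the map in (3.1) lies in $H^0(\mathcal F(-Z))$.

Apply Lemma 3.1 to $f^n$, with $f\in\mathfrak m$ general. Since $c_1(\mathcal F)=K+E+2M$, formula (2.1) gives
$$\dim \frac{H^0(\mathcal F)}{H^0(\mathcal F(-nZ))}\ \ge\ -nZ\cdot(nZ-E)+2n\,M\cdot Z. \tag{3.2}$$
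We have $-Z\cdot(Z-E)\ge0$, so the case $n=1$ gives $\tau\ge 2M\cdot Z$.

For general $s\in\omega$, the module $\omega/Rs$ is zero or Cohen–Macaulay of dimension one. It needs $r-1$ generators. Its multiplicity is $M\cdot Z$, because the zero divisor of $s\in H^0(M)$ has no exceptional component. The number of generators of a Cohen–Macaulay module is at most its multiplicity. Thus $M\cdot Z\ge r-1$, which proves the first bound.

If $X$ is Gorenstein, then $M$ is trivial. For $n=2$, the right side of (3.2) is at least $-2Z^2$. The image of $\Omega^1_R$ in the quotient on the left is killed by $\mathfrak m$, so it has dimension at most $\operatorname{embdim}X$. Hence $\tau\ge 2\operatorname{mult}X-\operatorname{embdim}X$. Abhyankar's inequality $\operatorname{embdim}X\le\operatorname{mult}X+1$ completes the proof. ∎

## 4. Regluing and moduli

Let $\mathcal L\subset\Theta$ be a coherent subsheaf and let $\xi_1,\dots,\xi_N\in H^1(Y,\mathcal L)$. Cover $E$ by two Stein open sets $V_0,V_1$. For example, remove a point from each component, take a Stein neighbourhood of the rest [Si], and take disjoint balls around the removed points.

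Represent $\xi_j$ by $v_j\in\mathcal L(V_0\cap V_1)$. After slightly shrinking the $V_i$, glue them by the time-one flow of $\sum b_jv_j$. This gives a deformation $\mathcal Y\to B=(\mathbb C^N,0)$ of the germ of $Y$ along $E$. We call it the *regluing family* of the $\xi_j$.

**Lemma 4.1.** *Let $p:\mathcal Y\to\Delta$ be a deformation, over a disc, of the germ of $Y$ along $E$. Suppose that $h^1(\mathcal O_{Y_t})\ge p_g(X)$ for small $t$.*

*(a) The family blows down to a deformation $\mathcal X\to\Delta$ of $X$ with constant total geometric genus.*

*(b) Suppose that $p$ is the pull-back of a regluing family along a nonconstant arc, and that the $\xi_j$ are linearly independent in $H^1(U,\Theta)$. Then $\mathcal X\to\Delta$ is nontrivial.*

*Proof.* Part (a) is Riemenschneider's criterion [Ri]. The map $p$ has a 1-convex representative, which we always use. The sheaf $R^1p_*\mathcal O$ is coherent, with fibres $H^1(\mathcal O_{Y_t})$. By hypothesis it is free of rank $p_g$ near $0$. So functions on the fibres extend, and the relative Remmert reduction has as its fibres the Remmert reductions of the $Y_t$.

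For (b), write the arc as $t^k\beta+\cdots$ with $\beta\ne0$, and put $v=\sum\beta_jv_j$. Modulo $t^{k+1}$, the induced deformation of $U$ has gluing map $1+t^kv$.

Suppose that $\mathcal X$ is trivial. Then $1+t^kv=\alpha_1^{-1}\alpha_0$, where $\alpha_i$ is an automorphism of the trivial deformation of $U\cap V_i$ which is the identity modulo $t$. Write $\alpha_i=\exp(\sum_{j=1}^k t^jw_{ij})$. Since $t^kv$ is central modulo $t^{k+1}$, we get $v=w_{0k}-w_{1k}$. So $v$ is a coboundary on $U$, a contradiction. ∎

The next lemma is a variant of the local Fischer–Grauert theorem (cf. [HM]).

**Lemma 4.2.** *Let $\mathcal X\to\Delta$ be a deformation of $X$. Suppose that each fibre has a singular point with $\tau\ge\tau(X)$, and that only countably many isomorphism classes of singularities occur. Then the deformation is trivial.*

*Proof.* Let $\mathcal T$ be the direct image on $\Delta$ of the relative $T^1$ sheaf. It is coherent, and $\mathcal T/t\mathcal T$ injects into $T^1_X$. Its fibre at a small $t\neq0$ is $\bigoplus_xT^1_{X_t,x}$. So $\mathcal T$ is free of rank $\tau(X)$, and each fibre has exactly one point with $T^1\ne0$. These points form a section.

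Embed $\mathcal X$ in $\mathbb C^n\times\Delta$ so that this section is $\{0\}\times\Delta$. Let $F_1(z,t),\dots,F_m(z,t)$ be its equations. The Kodaira–Spencer class $\kappa\in\mathcal T$ is represented by $(\partial_tF_i)$.

Let $J_k(t)$ be the ideal generated by the $F_i(\cdot,t)$ in $A_k=\mathbb C\{z\}/(z)^k$. Outside a discrete set, $t\mapsto J_k(t)$ is a holomorphic map to a Grassmannian. Uncountably many of the germs $(X_t,0)$ are isomorphic, so uncountably many $J_k(t)$ lie in one orbit of the algebraic group $\operatorname{Aut}A_k$. Orbits are Zariski locally closed. By the identity theorem, $J_k(t)$ lies in this orbit on an open set with countable complement.

Choose $t$ in this open set for every $k$; this excludes only countably many values. Differentiating, we find for each $k$ a vector field $\eta_k$ with
$$\partial_tF_i\equiv\eta_kF_i \pmod{(F_1,\dots,F_m)+(z)^k}\quad\text{for all } i.$$
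By Krull's intersection theorem, $(\partial_tF_i)$ lies in the Jacobian submodule of $\mathcal O_{X_t,0}^m$. Thus $\kappa(t)=0$.

Since $\mathcal T$ is free, $\kappa=0$. So $\partial_t$ lifts to a vector field on $\mathcal X$, whose flow trivialises the family. ∎

## 5. Proof of Theorem B

In this section $p_g>0$ and $Y$ is the **minimal** resolution. Thus $K$ is nef.

### 5.1. Three cycles

Let $W$ be a minimal effective cycle with $h^1(\mathcal O_W)=p_g$, and put $M=K+W$. For $E_i\le W$, the sections of $\omega_W=\mathcal O_W(M)$ that vanish on $E_i$ form $H^0(\omega_{W-E_i})$. By minimality of $W$, this is a proper subspace. Hence:

**(5.1)** *A general section of $\mathcal O_W(M)$ is nonzero on each $E_i\le W$. In particular $M\cdot E_i\ge0$ for these components.*

Let $\mathfrak n$ be the kernel of $H^0(\mathcal O_W)\to H^0(\mathcal O_{W_{\rm red}})$. Let $Z=\sum z_iE_i$ be the largest cycle $Z\le W$ on which all elements of $\mathfrak n$ vanish. It exists because cycles have no embedded points, and $Z\ge W_{\rm red}$. Put
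$$D=W-Z.$$
If $W$ has $k$ connected components, then
$$\mathfrak n=H^0(\mathcal O_D(-Z)),\qquad h^0(\mathcal O_W)=k+\dim\mathfrak n. \tag{5.2}$$
Maximality of $Z$ gives:

**(5.3)** *A general $\varphi\in H^0(\mathcal O_D(-Z))$ is nonzero on each $E_i\le D$. In particular $Z\cdot E_i\le0$ for these components.*

**Lemma 5.1.** *Suppose that $D$ and $Z$ lift to flat families of compact divisors $D_t,Z_t$ in a deformation of $Y$, and that*
$$(D_t,\mathcal O_{D_t}(-Z_t))\cong(D,\mathcal O_D(-Z)).$$
*Then $h^1(\mathcal O_{Y_t})\ge p_g$ for small $t$.*

*Proof.* The divisor $W_t=D_t+Z_t$ is a disjoint union of $k$ pieces, each containing part of $Z_t$. The sequence
$$0\to\mathcal O_{D_t}(-Z_t)\to\mathcal O_{W_t}\to\mathcal O_{Z_t}\to0$$
and (5.2) give $h^0(\mathcal O_{W_t})\ge h^0(\mathcal O_W)$. The Euler characteristic is constant, so $h^1(\mathcal O_{Y_t})\ge h^1(\mathcal O_{W_t})\ge p_g$. ∎

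### 5.2. The main count

By (5.3), multiplication by $\varphi$ gives injections $\mathcal O_D\hookrightarrow\mathcal O_D(-Z)\hookrightarrow\mathcal O_W$. Tensoring with $S$, we obtain $h^0(S|_D)\le h^0(S|_W)$. By (2.1), $\chi(S|_A)=-A(A+2K+E)$. Therefore
$$\begin{aligned}
\dim\operatorname{im}\big(H^1(S(-D))\to H^1(S)\big)&=h^1(S)-h^1(S|_D)\\
&\ge h^1(S|_W)-h^1(S|_D)\\
&\ge\chi(S|_D)-\chi(S|_W)\\
&=Z\cdot(2M+E-Z)=:c.
\end{aligned}\tag{5.4}$$

Write $c=\sum c_i$, where
$$c_i=2z_i\,M\cdot E_i+(z_i-1)(-Z\cdot E_i).$$
Every $c_i$ is nonnegative:

* If $E_i\not\le W$, then $z_i=0$ and $c_i=Z\cdot E_i\ge0$.
* If $E_i\le D$, both terms are nonnegative by (5.1) and (5.3).
* If $E_i\le W$ but $E_i\not\le D$, substitute $-Z=D+K-M$ to get
$$c_i=(z_i+1)\,M\cdot E_i+(z_i-1)(D\cdot E_i+K\cdot E_i)\ge0. \tag{5.5}$$

**Suppose that $c>0$.** By (5.4) and (2.3), some class in $H^1(S(-D))$ has nonzero image in $H^1(U,\Theta)$. Take its regluing family. The flow of a section of $S(-D)$ preserves every $E_i$. It acts as the identity on $\mathcal O_D$ and on $\mathcal O(-Z)/\mathcal O(-W)$. So Lemmas 5.1 and 4.1 prove Theorem B in this case.

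### 5.3. The structure when $c=0$

From now on all $c_i$ vanish. Since $E$ is connected, $W$ has full support. Also $M\cdot E_i=0$ and $(z_i-1)Z\cdot E_i=0$ for all $i$.

By (5.1), $\mathcal O_W(M)$ has a nowhere vanishing section. It lifts to $Y$ because $H^1(K)=0$. Hence
$$K\sim-W,$$
and $X$ is Gorenstein. It follows that $H^1(\mathcal O(-W))=0$. So $\mathfrak m=H^0(\mathcal O(-Z))$ surjects onto $\mathfrak n$. Moreover $\omega_D=\mathcal O_D(-Z)$.

The class $-Z\sim K+D$ is nef: use (5.3) on the components of $D$, and nefness of $K$ on the others. Put
$$d=-Z^2=-Z\cdot E>0.$$

**Lemma 5.2.** *Suppose that $D\neq0$. Every component $C$ of $E$ not contained in $D$ is a smooth rational curve, with coefficient $1$ in $Z$. It meets exactly one other component $E_j$, transversally in one point. This $E_j$ has coefficient $1$ in both $D$ and $Z$.*

*Proof.* First suppose that $C$ meets $D$. By (5.5), its coefficient in $Z$, and hence in $W$, is $1$. Adjunction gives
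$$2p_a(C)-2=-(W-C)\cdot C.$$
Components of $D$ have coefficient at least $2$ in $W$. So $p_a(C)=0$ and $(W-C)\cdot C=2$, which gives all the assertions for $C$.

In particular, such a curve meets no other component outside $D$. Since $E$ is connected, every component outside $D$ is of this kind. ∎

We call these curves *leaves*. For a leaf $C$,
$$h^1(\mathcal O_C(C))=-C^2-1=-Z\cdot C>0. \tag{5.6}$$

**Lemma 5.3.** *A general $f\in\mathfrak m$ has divisor $Z+H$, where $H$ has no exceptional component. If $D\ne0$, then $H$ avoids the points where the leaves meet $D$.*

*Proof.* Suppose that $D\ne0$. By (5.3) and the surjectivity of $\mathfrak m\to\mathfrak n=H^0(\omega_D)$, it suffices to show that a point $q=C\cap D$, with $C$ a leaf, is not a base point of $\omega_D$.

The scheme $D$ is smooth at $q$. If $q$ were a base point, duality would give a function on $D$ with a simple pole at $q$ and no other pole. Its powers would show that $h^0(\mathcal O_D(nq))=h^0(\mathcal O_D)+n$. Hence $H^0(\omega_D(-nq))=H^0(\omega_D)$ for all $n$. All sections would then vanish on the component through $q$, contradicting (5.3).

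Suppose that $D=0$. Then $Z=W$ and $p_g=h^0(\mathcal O_W)=1$. Write $\operatorname{div}f=Z+A+H$, with $A$ an effective cycle and $H$ without exceptional components. The group $H^1(K+H)$ is a quotient of $H^1(K)=0$. Therefore
$$h^1(\mathcal O(H))=h^1(\mathcal O_W(H))=h^0(\mathcal O_W(-H))=0.$$
Lemma 3.1 for $\mathcal F=\mathcal O$ now reads $1=\chi(\mathcal O_{Z+A})+1$. Thus $(Z+A)\cdot A=0$. Since $-Z$ is nef and the intersection form is negative definite, $A=0$. ∎

Fix such an $f$. Let $N$ be the dimension of the image of $H^1(\Theta(-D))$ in $H^1(U,\Theta)$.

**Lemma 5.4.** *We have $N\ge d+1$. If $D\neq0$ and $H$ meets both $D$ and a leaf, then $N\ge d+2$.*

*Proof.* We have $\Theta(-D)^\vee\otimes\mathcal O(K)=\Omega^1(-Z)$ and $\chi(\Omega^1|_Z)=-Z^2=d$. By (2.2) and Lemma 3.1,
$$N\ge\dim\frac{H^0(Y,\Omega^1)}{H^0(Y,\Omega^1(-Z))}=d+\dim\ker\big(H^1(\Omega^1)\to H^1(\Omega^1(H))\big).$$
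Let $H'$ be a branch of $H$, with local equations $h_\alpha$. Its Chern class in $H^1(\Omega^1)$ is the coboundary of the forms $dh_\alpha/h_\alpha\in\Omega^1(H)$. So it lies in the kernel.

This class determines the numbers $H'\cdot E_i$, by pull-back to the normalisations of the $E_i$. In particular it is nonzero. By Lemma 5.3, a branch meeting $D$ and a branch meeting a leaf give linearly independent classes. ∎

### 5.4. The deformations when $c=0$

Let $\mathcal Y\to B=(\mathbb C^N,0)$ be the regluing family of $N$ classes in $H^1(\Theta(-D))$ that are independent in $H^1(U,\Theta)$. Put
$$E^+=D_{\rm red},\qquad d^+=-Z\cdot E^+.$$

**Case 1: $D=0$.** Here $\omega_Z$ is trivial and $\chi(\mathcal O_Z)=0$. We have $h^0(\mathcal O_Z(Z))=h^1(\mathcal O_Z(K))=0$, and hence $h^1(\mathcal O_Z(Z))=d$.

By (2.4) and Lemma 5.4, $Z$ lifts along a nonconstant arc in $B$. Since $\chi(\mathcal O_{Z_t})=0$, we have $h^1(\mathcal O_{Y_t})\ge h^1(\mathcal O_{Z_t})\ge1=p_g$. Lemma 4.1 applies.

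**Case 2: $D\ne0$ and $d^+>0$.** The gluing maps are the identity on the scheme $D$. So $D\times B$ is a relative Cartier divisor in $\mathcal Y$, and so is $E_i\times B$ for each $E_i\le D$.

By (2.4) and (5.6), all leaves lift over a reduced subgerm $B_1\subset B$ of codimension at most $d-d^+$. Thus $Z$ lifts over $B_1$. We obtain a holomorphic map
$$\lambda:B_1\to\operatorname{Pic}D,\qquad b\mapsto\mathcal O_D(-Z_b).$$

The restriction of $\lambda(b)$ to $D'=D-E^+$ is independent of $b$. Indeed, the leaves are disjoint from $D'$. For $E_i\le D$, the sheaf $\mathcal O_{D-E_i}(-E_i)$ is the ideal of $E_i$ in $D$, which does not vary.

So $\lambda$ maps into a coset of $\ker(\operatorname{Pic}D\to\operatorname{Pic}D')$. This Lie group has dimension
$$\rho=h^1(\mathcal O_D)-h^1(\mathcal O_{D'}).$$
Consequently $B_2=\lambda^{-1}(\lambda(0))$ satisfies
$$\dim B_2\ge N-(d-d^+)-\rho. \tag{5.7}$$
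By Lemmas 5.1 and 4.1, it suffices to prove that $\dim B_2>0$.

The sequence $0\to\omega_{D'}\to\omega_D\to\mathcal O_{E^+}(-Z)\to0$ shows that $\rho$ is the rank of
$$\mathfrak m\to H^0(\mathcal O_{E^+}(-Z)).$$
The curve $E^+$ is connected, by Lemma 5.2.

We use the following elementary fact. A nef line bundle of degree $n$ on a connected reduced curve has $h^0\le n+1$, and equality implies that it is globally generated. To see this, subtract $n$ smooth points, avoiding any given point, so that the degree becomes zero on every component. A nonzero section of the resulting bundle vanishes nowhere.

Thus $\rho\le d^++1$. If there is a leaf, then $H$ meets it by (5.6), and $H$ meets $D$ because $d^+>0$. Hence $N\ge d+2$, and (5.7) gives $\dim B_2\ge1$.

If there is no leaf, then $E^+=E$ and $d^+=d$. Since $N\ge d+1$, it remains to exclude $\rho=d+1$. In that case $\mathfrak m\mathcal O_Y=\mathcal O(-Z)$ by the fact above, so $\operatorname{mult}X=d$. Also $\operatorname{embdim}X\ge d+1$, because $\mathfrak m^2$ maps to zero in $H^0(\mathcal O_E(-Z))$.

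A general Artinian reduction of $R$ then has length $d$ and embedding dimension at least $d-1$. So its maximal ideal has square zero. It is Gorenstein, hence $d\le2$. Thus $X$ is a double point, and
$$\mathfrak m/\mathfrak m^2\to H^0(\mathcal O_E(-Z))$$
is bijective.

Since $X$ is not of type $A_n$, the quadratic part of its equation is a square. So there is $x\in\mathfrak m\setminus\mathfrak m^2$ with $x^2\in\mathfrak m^3$. This $x$ has order at least $3z_i/2$ along each $E_i$, and therefore maps to zero. This is a contradiction.

**Case 3: $D\ne0$ and $d^+=0$.** Now $Z\cdot D=0$, so $\chi(\mathcal O_Z)=\frac12Z\cdot D=0$. The curve $H$ meets $E$ only at points of the leaves outside $D$. We use a different regluing.

At each point of $H\cap E$, choose coordinates $(u,x)$ with $E=\{x=0\}$. There $f=xh$, where $h$ is an equation of $H$. Work in a sufficiently thin neighbourhood of $E$. Let $V_1$ be the union of the small sets $\{|u|<2\epsilon\}$, and let $V_0$ be the complement of the sets $\{|u|\le\epsilon\}$. Then $D\subset V_0$ and $H\cap V_0=\emptyset$. On $V_0\cap V_1$, the functions $(u,f)$ are coordinates.

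Glue the point $(u,f)$ of $V_0$ to the point $(u,f-t)$ of $V_1$. This gives a deformation $\mathcal Y\to\Delta$ containing $D\times\Delta$. The functions $f$ on $V_0$ and $f+t$ on $V_1$ glue to a function $F$.

Likewise, the divisors $\{f=t\}$ in $V_0\times\Delta$ and $\{x=0\}$ in $V_1\times\Delta$ glue to a relative Cartier divisor with central fibre $Z$. After shrinking, it is proper over $\Delta$. Its fibres satisfy $\chi(\mathcal O_{Z_t})=0$, so $h^1(\mathcal O_{Z_t})\ge1$. We also have
$$h^1(\mathcal O_D)=h^0(\omega_D)=\dim\mathfrak n=p_g-1\ge1.$$

The function $F$ equals $0$ on the support of $D$ and $t$ on $Z_t$. For $t\ne0$, these curves therefore lie in different connected components of the exceptional set. Hence $h^1(\mathcal O_{Y_t})\ge p_g$, and the family blows down by Lemma 4.1(a). For $t\neq0$, the fibre $X_t$ has at least two singular points, so the deformation is nontrivial.

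This completes the proof of Theorem B. ∎

## 6. The second plurigenus under deformation

The next lemma is a special case of Ishii's semicontinuity theorem [Is]. We give a proof by extension of forms, in the spirit of [Kw].

**Lemma 6.1.** *Let $\mathcal X\to\Delta$ be any deformation of a singularity $X$ with $\delta_2(X)=0$. For small $t$, all singularities of $X_t$ have $\delta_2=0$.*

*Proof.* Let $\Sigma$ be the critical locus, which is finite over $\Delta$. Let $\mathcal F$ be the reflexive extension of $\omega_{\mathcal X/\Delta}^{\otimes2}$ from $\mathcal X\setminus\Sigma$ to the normal threefold $\mathcal X$.

Choose a projective resolution $g:\mathcal Y\to\mathcal X$, an isomorphism outside $\Sigma$, with two properties. First, $\mathcal F$ generates an invertible sheaf on $\mathcal Y$. Second, $G+Y_0$ is a simple normal crossing divisor, where $G=g^{-1}(\Sigma)_{\rm red}$ and $Y_0$ is the strict transform of $X$.

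Outside $G$, identify $\omega_{\mathcal X/\Delta}$ with $\mathcal O(K_{\mathcal Y}+Y_0)$ by wedging with $dt/t$. The sheaf generated by $\mathcal F$ is then $\mathcal O(Q)$, where
$$Q=2(K_{\mathcal Y}+Y_0)+P$$
and $P$ is an integral divisor supported on $G$.

The restrictions of sections of $\mathcal F$ generate $Q|_{Y_0}=2K_{Y_0}+P|_{Y_0}$. Since $\delta_2(X)=0$, all coefficients of $P|_{Y_0}$ are at most $1$. Put
$$L=2(K_{\mathcal Y}+Y_0)+\lceil P/2\rceil .$$
For an integer $a$, we have $a\le\lceil a/2\rceil$ if and only if $a\le1$. Rounding commutes with restriction to $Y_0$, so $Q|_{Y_0}\le L|_{Y_0}$.

We have $L-Y_0=K_{\mathcal Y}+\lceil Q/2\rceil$. The divisor $Q/2$ is $g$-nef, and it is $g$-big because $g$ is bimeromorphic. Relative Kawamata–Viehweg vanishing (see [Na] for the analytic case) gives $R^1g_*\mathcal O(L-Y_0)=0$.

Hence, for every germ $\theta\in\mathcal F$, there is $\theta'\in g_*\mathcal O(L)\subset\mathcal F$ with the same restriction to $U$. Then $\theta-\theta'\in t\mathcal F$, by reflexivity. Nakayama's lemma gives $g_*\mathcal O(L)=\mathcal F$ after shrinking. Since $\mathcal F$ generates $\mathcal O(Q)$, it follows that $P\le\lceil P/2\rceil$. That is, $P\le G$.

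For small $t\ne0$, the pair $(\mathcal Y_t,G_t)$ is a good resolution of $X_t$. A reflexive sheaf on a normal threefold is Cohen–Macaulay outside a discrete set, so $\mathcal F|_{X_t}$ is reflexive. Thus every section of $2K$ on a punctured neighbourhood of a point of $X_t$ comes from $\mathcal F$. It therefore has at most simple poles along $G_t$. ∎

**Corollary 6.2.** *If $\delta_2(X)=0$, only finitely many resolution graphs occur in a small representative of the semi-universal deformation of $X$. Each is the graph of a singularity with $\delta_2=0$.*

*Proof.* The semi-universal deformation has an algebraic representative [El]. Its critical locus has a finite stratification on whose strata the graph of the minimal good resolution is constant. To obtain it, resolve over the geometric generic point of an irreducible subvariety of the critical locus, spread out, and use Noetherian induction.

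Shrink the representative so that it meets only strata whose closures contain the origin. By curve selection, each remaining graph occurs on all nearby fibres $X_t$, $t\neq0$, of some one-parameter deformation of $X$. Apply Lemma 6.1. ∎

## 7. Proof of Theorem C

A *star* is a rational singularity whose minimal resolution graph consists of a central vertex $E_0$ and four adjacent end vertices $E_1,\dots,E_4$. Being a star depends only on the weighted graph.

We use three published results.

* **(L1)** A singularity is taut and quasi-homogeneous if and only if it is listed ([La]; [St, §2]).
* **(L2)** If $X$ is taut, then $H^1(S)=0$ on its minimal good resolution (Laufer; see [W5, Theorem 9.1]).
* **(S)** A rational singularity that is not listed deforms into a star. That is, a star occurs in every representative of its semi-universal deformation ([St], Proposition 3.6 of the 2013 arXiv version).

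Stars have two further properties.

First, as in [St], a star has equisingular deformations in which the cross ratio of the four points on $E_0$ varies. They blow down because $p_g=0$ [W2]. So a star deforms into uncountably many isomorphism classes.

Second, a star has $\delta_2>0$. The divisor $2K+2E_0+E_1+\dots+E_4$ has degree $0$ on $E_0$ and degree $-E_i^2-2\ge0$ on each end $E_i$. Nef line bundles on a resolution of a rational singularity are globally generated [Li, Theorem 12.1]. So some section of $2K$ over $U$ has a double pole along $E_0$.

The implication (1) ⇒ (2) is trivial, and (3) ⇔ (4) is (L1).

**(2) ⇒ (3).** Choose a representative with only countably many isomorphism classes. By openness of versality, we may assume that it is versal at every point.

Suppose that $X$ is not rational. Among the non-rational singularities in this representative, choose $X'$ with the smallest $\tau$. Theorem B gives a nontrivial deformation of $X'$ in which every fibre has a non-rational point. By versality, the singularities of its nearby fibres occur in the chosen representative. They therefore fall into countably many classes, and the non-rational ones have $\tau\ge\tau(X')$. This contradicts Lemma 4.2.

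So $X$ is rational. No star occurs in the representative, since a star deforms into uncountably many classes. By (S), $X$ is listed.

**(4) ⇒ (5).** The good $\mathbb C^*$-action lifts to the minimal good resolution. Its Euler field is a section of $S$, which we claim vanishes nowhere.

This need only be checked at fixed points. There we can choose linearising coordinates in which $E$ is $\{xy=0\}$ or $\{x=0\}$. The field is then $ax\partial_x+by\partial_y$. In the first case $(a,b)\ne(0,0)$. In the second case $a\ne0$, since there are no fixed points outside $E$. In both cases the section of $S$ is nonzero at the point.

We obtain an exact sequence
$$0\to\mathcal O_Y\to S\to\mathcal O_Y(-K-E)\to0.$$
By (L2), $H^1(-K-E)=0$. Formula (2.2) gives $\delta_2(X)=0$.

**(5) ⇒ (3).** If a holomorphic two-form on $U$ had a pole along $E$, its square would have a pole of order at least two. So $\delta_2(X)=0$ implies that $X$ is rational. By Corollary 6.2, no star occurs in a small representative of its semi-universal deformation. By (S), $X$ is listed.

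**(5) ⇒ (1).** By Corollary 6.2, only finitely many graphs occur, and each is the graph of a singularity with $\delta_2=0$. Such a singularity is taut, by (5) ⇒ (3) ⇒ (4). So each graph accounts for a single isomorphism class, and $X$ is simple. ∎
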